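# Mixing and superdiffusion for (1+1)-dimensional wave maps into Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the long-time behavior of wave maps from $\mathbb R^{1+1}$ into a compact Lie group, with initial data drawn from the Gibbs measure. We prove that the Gibbs measure is mixing. For every semisimple group, we prove that the Noether charge spreads with dynamical exponent $3/2$. Its height function converges under the 1:2:3 scaling to a non-trivial random field, and the variance of the charge transported through a point is asymptotic to a positive multiple of $t^{2/3}$.

The proof places the wave map in a family of commuting flows, which includes Bäcklund transformations drawn from a canonical measure on the affine Grassmannian. Different flows are compared through a large-scale regularity theory in the spectral parameter. Mixing follows from a hidden Lorentz symmetry of the Gibbs measure.

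## 1. Introduction

Let $G$ be a compact Lie group with a bi-invariant metric and Lie algebra $\mathfrak g$. A map $\phi\colon\mathbb R^{1+1}\to G$ is a wave map exactly when $A=\phi^{-1}\partial_t\phi$ and $B=\phi^{-1}\partial_x\phi$ solve

$$\partial_tA=\partial_xB,\qquad \partial_tB=\partial_xA-[A,B].\tag{1.1}$$

In physics, (1.1) is called the principal chiral model. Under its Gibbs measure $\mu_\beta$, the fields $A$ and $B$ are independent $\mathfrak g$-valued white noises of variance $\beta^{-1}$. Bringmann [B] constructed global solutions for such data and proved that $\mu_\beta$ is invariant. This produces a system in thermal equilibrium, but it does not say how the states at distant times are related. Two questions arise.

(I) Does the solution forget its initial data?

(II) The first equation in (1.1) is the conservation law for the Noether charge $\int A\,dx$. How long does the charge in an interval of length $\ell$ take to relax?

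The relaxation time is $\ell$ for free waves and $\ell^2$ for a diffusive system. For wave maps it lies strictly in between.

**Theorem 1.1 (Informal version).** *For every compact Lie group $G$, the Gibbs measure is mixing under (1.1). If $G$ is semisimple, the charge in an interval of length $\ell$ relaxes on the time scale $\ell^{3/2}$, and its fluctuations have a non-trivial scaling limit.*

Three comments are in order.

(i) The exponent $3/2$ is that of the Kardar–Parisi–Zhang (KPZ) equation, although (1.1) is deterministic and reversible. It is the same for all semisimple groups, including the exceptional ones.

(ii) It is asked in [B] whether integrable methods can be applied at the regularity of the Gibbs measure. Our argument rests on such methods. From [B] we take only the convergence of the smooth approximations, and we obtain a second proof of invariance along the way.

(iii) We do not find a formula for the scaling limit, and we do not treat targets other than Lie groups.

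### 1.1. Earlier work

**1.1.1. Random wave maps.** Bringmann, Lührmann, and Staffilani [BLS] proved local well-posedness for Brownian data and any compact target. Brzeźniak and Jendrej [BJ] obtained global random fields with values in spheres as subsequential limits of a discrete model. The global theory for Lie groups is due to Bringmann [B]. None of these works addresses correlations at large times. The integrability of (1.1) for smooth data goes back to [Po, ZM], and its formulation through loop groups is developed in [TU].

**1.1.2. Superdiffusion.** The exponent $3/2$ was observed numerically in the quantum Heisenberg chain [LZP] and in a classical spin chain [KP]. It was explained heuristically by the motion of large solitons [GV]. Ilievski et al. [I] predicted it for integrable models with any simple symmetry group, including Lorentz-invariant field theories. See [T, U] for recent numerical and heuristic work.

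On the rigorous side, the exponent is known for stochastic dynamics such as the KPZ equation [BQS]. Aggarwal and Nicoletti [AN] determined the equilibrium current fluctuations of the Toda lattice, which are of order $t^{1/2}$. Theorem 1.3 below confirms the exponent predicted in [I] for the classical principal chiral model.

### 1.2. Main results

Let $(A_N,B_N)$ be the smooth solution of (1.1) whose initial data is the Littlewood–Paley truncation, at dyadic frequency $N$, of a sample from $\mu_\beta$. By [B, Theorem 1.2], for every $s<1/2$ these solutions converge almost surely in $C^0_t\mathcal C^{s-1}_x$ on compact sets. We denote the limit by $(A,B)$.

**Theorem 1.2 (Mixing).** *Let $G$ be a compact Lie group and $\beta>0$. For all $F,F'\in L^2(\mu_\beta)$,*

$$\lim_{t\to\infty}\mathbb E\big[F(A(t),B(t))\,F'(A(0),B(0))\big]=\int F\,d\mu_\beta\int F'\,d\mu_\beta .$$

The *height function* $h\colon\mathbb R^2\to\mathfrak g$ is defined by

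$$\partial_xh=A,\qquad\partial_th=B,\qquad h(0,0)=0.$$

Thus $h(t,0)$ is the charge that crosses the origin up to time $t$. The height functions $h_N$ of the smooth solutions converge locally uniformly to $h$. Indeed, $\partial_xh_N$ converges in $C_t^0\mathcal C^{s-1}_x$ with $s>0$, and $\frac d{dt}\int\chi h_N\,dx=\int\chi B_N\,dx$ converges for every test function $\chi$.

**Theorem 1.3 (Superdiffusion and scaling limit).** *Let $\mathfrak g\ne0$ be semisimple and $\beta>0$. As $L\to\infty$, the field*

$$h_L(t,x)=L^{-1}h(L^3t,L^2x)$$

*converges in law, for the locally uniform topology, to a continuous random field $\mathfrak h$. Moreover:*

(i) *The field $\mathfrak h$ has stationary increments and is invariant in law under the above scaling. For each $t$, the process $\mathfrak h(t,\cdot)-\mathfrak h(t,0)$ is a two-sided Brownian motion of variance $\beta^{-1}$.*

(ii) *As $t\to\infty$, the pair $(\mathfrak h(t,\cdot)-\mathfrak h(t,0),\ \mathfrak h(0,\cdot))$ converges in law to a pair of independent Brownian motions.*

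(iii) *For every $m\ge1$ there is a constant $\kappa_m>0$ such that, for all $\epsilon>0$ and $t\ge1$,*

$$\big(\mathbb E|h(t,0)|^m\big)^{1/m}=\kappa_m\,t^{1/3}+O_{m,\epsilon}\big(t^{5/16+\epsilon}\big).$$

This answers (II). Let $Q_\ell(t)=h(t,\ell)-h(t,0)$ be the charge in $[0,\ell]$. As $\ell\to\infty$, the correlation between $Q_\ell(T\ell^{3/2})$ and $Q_\ell(0)$ converges to a function of $T$. This function tends to one as $T\to0$ and to zero as $T\to\infty$.

**Remark 1.4.** Semisimplicity is necessary. On the center of $\mathfrak g$, equation (1.1) is the free wave equation, and $h(t,0)$ has size $t^{1/2}$.

## 2. Overview of the argument

**2.1. Commuting flows.** The Lax pair of (1.1) depends on a spectral parameter $w$ and has poles at $w=\pm1$. Transport along a null line therefore produces a random loop with one singularity. We consider such loops with a singularity at any real point, together with rational loops that have complex poles. Their laws commute under convolution. This lets us build a random field with one coordinate for each singularity, two of which are the null coordinates of the wave map.

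Refactorization of loops is a standard source of Yang–Baxter maps [RV], and product measures preserved by such maps are studied in [CS, SU].

**2.2. Regularity in the spectral parameter.** Put $z=-1/w$. The height function is, up to sign, the derivative at $z=0$ of the transport matrix. The logarithm of the norm of this matrix is subharmonic and vanishes for real $z$. This alone gives linear decay at the real axis, which only yields $h(t,0)=O(t^{1/2})$.

We show that the decay is almost quadratic for as long as the logarithm is large. The reason is that blow-up limits solve a linear elliptic system, which we identify by comparison with the rational flows. The scheme of compactness and iteration comes from homogenization theory [AL, AS].

**2.3. Renormalization.** Moving the poles from $\pm1$ to $\pm2$ gives a rescaled copy of the wave map inside the same field. The regularity theory shows that the two height functions are close. This couples $h_L$ with $h_{L/2}$ up to an error $L^{-1/16+\epsilon}$, which is summable over dyadic scales.

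**2.4. Hidden symmetry.** A Lorentz boost does not preserve $\mu_\beta$. It does so, modulo conjugation by $G$, when combined with the spectral deformation of [Po]. An argument of Mautner type then gives mixing. In the scaling limit the boost becomes a Galilean shear, and the same argument gives Theorem 1.3(ii).

**2.5. Structure of the article.** Section 3 fixes notation. Sections 4 and 5 construct the commuting flows. Section 6 estimates the size of the transport matrices, and Section 7 contains the regularity theory. Both main theorems are proved in Section 8.

## 3. Preliminaries

### 3.1. Lie algebras

The Lie algebra is the orthogonal sum of its center and its simple ideals. Equation (1.1) and the white noise split accordingly into independent components. On the center, $A\pm B$ are translated at unit speed, which is mixing. We may therefore assume that $\mathfrak g$ is simple. Since (1.1) does not involve the inner product, we may rescale the latter so that $\beta=1/2$.

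We replace $G$ by the adjoint group and identify $\mathfrak g$ with $\operatorname{ad}\mathfrak g$. Then $G_{\mathbb C}$ consists of complex orthogonal matrices. Their operator norms satisfy $\|g^{-1}\|=\|g\|\ge1$, with equality on $G$.

Fix a maximal abelian subalgebra $\mathfrak t$, a set of positive roots, and the corresponding unipotent subgroups $N_\pm$. On $\mathfrak a=i\mathfrak t$ we use the norm

$$\Phi(Y)=\max_\alpha\alpha(Y)=\log\|e^Y\|,$$

where $\alpha$ runs over the roots. For a long root $\alpha$, let $\mathcal U_\alpha$ be the open cone on which $\alpha$ is the only maximizer. These cones are non-empty and have dense union, and the long roots span $\mathfrak a^*$. We also fix a basis $\lambda_1,\dots,\lambda_d$ of $\mathfrak a$ consisting of antidominant elements of the coroot lattice.

We write the Iwasawa decomposition as $g=n\,e^{\sigma(g)}k(g)$, with $n\in N_-$, $\sigma(g)\in\mathfrak a$, and $k(g)\in G$. It satisfies

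$$\Phi(\sigma(g))\le\log\|g\|,\qquad\sigma(gg')=\sigma(g)+\sigma(k(g)g').\tag{3.1}$$

The $L^m(\mathbb P)$-norm is denoted by $\|\cdot\|_m$. Constants may depend on $\mathfrak g$, $m$, and $\epsilon$.

### 3.2. Loops

Let $\mathbb H$ be the upper half-plane and $\mathbb D_r^+=\{z\in\mathbb H:|z|<r\}$. We regard functions of $w$ also as functions of $z=-1/w$, and we write $y=\operatorname{Im}z$.

Let $K\subset\mathbb C$ be finite and symmetric under conjugation. We denote by $\mathcal G_K$ the Polish group of holomorphic maps $g\colon\widehat{\mathbb C}\setminus K\to G_{\mathbb C}$ with $g(\infty)=I$ and $g(\mathbb R\setminus K)\subset G$. Expanding $g=I+\operatorname{res}(g)/w+\dots$ at infinity defines an additive map $\operatorname{res}\colon\mathcal G_K\to\mathfrak g$.

If $K$ and $K'$ are disjoint, Liouville's theorem shows that multiplication $\mathcal G_K\times\mathcal G_{K'}\to\mathcal G_{K\cup K'}$ is injective. By the Lusin–Souslin theorem, it has a Borel image and a Borel inverse.

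Suppose that $\psi$ is subharmonic on $\mathbb D_r^+$, satisfies $0\le\psi\le M$, and tends to zero on the real segment. Its extension by zero is then subharmonic on the disc. Comparison with harmonic measure gives

$$\psi(z)\le CMy/r\qquad\text{on }\mathbb D^+_{3r/4}.\tag{3.2}$$

For a loop $g$ that is holomorphic in $|z|<r$, we put $D_r(g)=\sup_{z\in\mathbb D_r^+}\log\|g(z)\|$. By reflection, this is also the supremum over the full disc. Applying (3.2) to $\log\|g\|$ and expanding at $z=iy$, we obtain

$$D_{r'}(g)\le C\frac{r'}rD_r(g)\quad(r'\le r),\qquad|\operatorname{res}g|\le\frac CrD_r(g).\tag{3.3}$$

## 4. Commuting random loops

### 4.1. Brownian loops

Let $W$ be a standard $\mathfrak g$-valued Brownian motion and $a\in\mathbb R$. Consider the Stratonovich equation

$$dg_s=g_s\circ\frac{dW_s}{w-a},\qquad g_0=I.\tag{4.1}$$

Its solution is a power series in $1/(w-a)$ whose coefficients are iterated integrals of $W$. These decay factorially [Ly], so $g_s\in\mathcal G_{\{a\}}$. The laws $\nu_{a,s}$ of $g_s$ form a convolution semigroup and are invariant under conjugation by $G$. Also $\operatorname{res}g_s=W_s$.

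### 4.2. Bäcklund loops

Let $\mathcal O=\mathbb C[[\tau]]$, and let $\mathrm{Gr}=G_{\mathbb C}(\mathbb C((\tau)))/G_{\mathbb C}(\mathcal O)$ be the affine Grassmannian. For $\lambda\in\{\lambda_1,\dots,\lambda_d\}$, let $\mathrm{Gr}^\lambda$ be the $G_{\mathbb C}(\mathcal O)$-orbit of $\tau^\lambda$. We use two known facts.

**(G1)** Every point of $\mathrm{Gr}^\lambda$ has a unique representative $P(\tau)$ that is a Laurent polynomial, maps the unit circle into $G$, and satisfies $P(1)=I$ [PS, Chapter 8].

**(G2)** The closure of $\mathrm{Gr}^\lambda$ is a normal, Gorenstein projective variety with rational singularities. The complement of $\mathrm{Gr}^\lambda$ in it has codimension at least two [Z, Section 2.1].

The pole of $P$ at the origin has order at most $\Phi(\lambda)$. The maximum principle therefore gives

$$\|P(\tau)\|\le|\tau|^{-\Phi(\lambda)}\qquad(0<|\tau|\le1).\tag{4.2}$$

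In particular, $P$ ranges over a bounded set of Laurent polynomials of bounded degree, and it depends continuously on the point of $\mathrm{Gr}^\lambda$.

For $\zeta\in\mathbb H$, put $b_\zeta(w)=(w-\zeta)/(w-\bar\zeta)$. Then $P\circ b_\zeta\in\mathcal G_{\{\zeta,\bar\zeta\}}$. We now construct the law from which $P$ will be drawn. The relation between determinant lines and canonical bundles used here is classical [PS, BD].

Let $\zeta_1,\dots,\zeta_n\in\mathbb H$ be distinct. Let $\mathcal M$ be a product of $n$ orbits $\mathrm{Gr}^\lambda$, where the $j$-th factor uses $\tau=b_{\zeta_j}(w)$ as its local coordinate. Let $\mathcal H\subset L^2(\mathbb R;\mathfrak g_{\mathbb C})$ be the Hardy space of $\mathbb H$, and put $b=\prod_jb_{\zeta_j}$.

For large $l$, Laurent expansion at the points $\zeta_j$ identifies $b^{-l}\mathcal H/b^l\mathcal H$ with the direct sum of $n$ copies of $\tau^{-l}\mathfrak g_{\mathbb C}(\mathcal O)/\tau^l\mathfrak g_{\mathbb C}(\mathcal O)$. The complex bilinear form $\int_{\mathbb R}\langle\xi,\eta\rangle\,dw$ becomes $2\pi i$ times the sum of the residues. A point $(P_j)$ of $\mathcal M$ determines the lattices $P_j\mathfrak g_{\mathbb C}(\mathcal O)$, and hence a subspace

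$$b^l\mathcal H\subset\Lambda\subset b^{-l}\mathcal H.$$

Each of $\mathcal H$ and $\Lambda$ is its own annihilator for the bilinear form. The tangent space of $\mathcal M$ at this point is $\mathcal H/(\mathcal H\cap\Lambda)$.

For a closed subspace $\mathcal N$ of finite codimension in both $\mathcal H$ and $\Lambda$, define

$$\det(\Lambda:\mathcal H)=\det(\Lambda/\mathcal N)\otimes\det(\mathcal H/\mathcal N)^{-1}.$$

Neither this line nor the Hermitian norm it inherits from $L^2$ depends on $\mathcal N$. For $\mathcal N=\mathcal H\cap\Lambda$, the bilinear form puts $\Lambda/\mathcal N$ in duality with the tangent space. Thus $\det(\Lambda:\mathcal H)$ is the square of the canonical bundle of $\mathcal M$, and the canonical bundle acquires a Hermitian norm. We set

$$\mathrm{vol}_{\mathcal M}=|\omega\wedge\bar\omega|/\|\omega\|^2,$$

where $\omega$ is any non-vanishing local holomorphic form of top degree.

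**Lemma 4.1.** *For $n=1$, the measure $\mathrm{vol}_{\mathcal M}$ is finite, has full support, is invariant under $G$, and does not depend on $\zeta_1$.*

*Proof.* Take $\mathcal N=b^l\mathcal H$. Then $\Lambda/\mathcal N$ is the tautological bundle of a finite-dimensional Grassmannian. Hence $\det(\Lambda:\mathcal H)$ and its norm extend continuously to the closure of $\mathrm{Gr}^\lambda$.

By (G2), the identification with the square of the canonical bundle also extends. Near any point of the closure, we therefore have $\mathrm{vol}_{\mathcal M}\le C|\omega\wedge\bar\omega|$, where $\omega$ generates the dualizing sheaf. Since the singularities are rational, $\omega$ extends holomorphically to a resolution. Thus $\mathrm{vol}_{\mathcal M}$ is finite.

The density is positive by construction. Both the Hermitian and the bilinear form are preserved by $G$ and by the maps $\xi(w)\mapsto\sqrt c\,\xi(cw+a)$, where $c>0$ and $a\in\mathbb R$. This gives the last two claims. ∎

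We draw $P$ from the normalized measure and denote the law of $P\circ b_\zeta$ by $\nu_{\lambda,\zeta}$. It is invariant under conjugation by $G$.

### 4.3. Commutativity

**Proposition 4.2.** *Any two of the measures $\nu_{a,s}$ and $\nu_{\lambda,\zeta}$ with disjoint singularities commute under convolution.*

*Proof.* **Step 1: Two Bäcklund loops.** Let $g_j=P_j\circ b_{\zeta_j}$ for $j=1,2$. The product $g_1g_2$ defines a point of the corresponding $\mathcal M=\mathcal M_1\times\mathcal M_2$. Its first coordinate is $P_1$. Its second coordinate is the translate of $P_2$ by the germ of $g_1$ at $\zeta_2$. This gives a bijection of $\mathcal M$, and we claim that it maps $\mathrm{vol}_{\mathcal M_1}\otimes\mathrm{vol}_{\mathcal M_2}$ to $\mathrm{vol}_{\mathcal M}$.

The associated subspace is $\Lambda=g_1g_2\mathcal H$. Choosing a common subspace $\mathcal N$, we obtain an isometry

$$\det(\Lambda:\mathcal H)=\det(g_1\mathcal H:\mathcal H)\otimes\det(\Lambda:g_1\mathcal H).$$

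The spaces $\mathcal H$ and $g_1\mathcal H$ differ only at $\zeta_1$, while $g_1\mathcal H$ and $\Lambda$ differ only at $\zeta_2$. The residue pairing is the direct sum of the two local pairings. So the two factors correspond to the squared canonical bundles of $\mathcal M_1$ and $\mathcal M_2$.

The first factor carries the norm that defines $\mathrm{vol}_{\mathcal M_1}$. Multiplication by $g_1$ preserves both forms on $L^2$ and maps the pair $(g_2\mathcal H,\mathcal H)$ to $(\Lambda,g_1\mathcal H)$. On tangent spaces, it induces the derivative of the translation of $\mathcal M_2$ by $g_1$. The second factor therefore carries the norm that defines the translate of $\mathrm{vol}_{\mathcal M_2}$. Fubini's theorem proves the claim.

The definition of $\mathrm{vol}_{\mathcal M}$ does not depend on the order of the two points. By reflection and Liouville's theorem, a rational loop with poles at $\zeta_j,\bar\zeta_j$ is determined by its point in $\mathcal M$. Hence $g_1g_2$ and $g_2g_1$ have the same law.

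**Step 2: Brownian loops.** A law on $\mathcal G_K$ is determined by the joint laws of the values at finitely many real points $w_1,\dots,w_n\notin K$. By the Peter–Weyl theorem, it is therefore determined by the matrices

$$\widehat\nu=\mathbb E\,\pi(g(w_1),\dots,g(w_n)),$$

where $\pi$ is a finite-dimensional representation of $G^n$. Convolution becomes matrix multiplication. If $(e_c)$ is an orthonormal basis of $\mathfrak g$, then

$$\widehat\nu_{a,s}=e^{s\mathcal L_a},\qquad\mathcal L_a=\frac12\sum_cd\pi\Big(\frac{e_c}{w_1-a},\dots,\frac{e_c}{w_n-a}\Big)^2.$$

Write $P(e^{i\varphi})=\exp(\varphi Y+\varphi^2Y'+O(\varphi^3))$. The variables $Y,Y'\in\mathfrak g$ are bounded and have $G$-invariant laws. Hence they are centered, and $Y$ has covariance $c_\lambda\mathrm{Id}$. We have $c_\lambda>0$, because $Y\neq0$ at $P=\tau^\lambda$ and the law has full support.

Since $b_{a+i\delta}(w)=\exp(-2i\delta/(w-a)+O(\delta^3))$, it follows that

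$$\widehat\nu_{\lambda,a+i\delta}=I+4c_\lambda\delta^2\mathcal L_a+O(\delta^3).$$

Letting $\delta\to0$ in Step 1, we find that $\mathcal L_a$ commutes with every $\widehat\nu_{\lambda,\zeta}$. A second such limit shows that it commutes with every $\mathcal L_{a'}$. ∎

## 5. The multi-time field

We call two kinds of objects *directions*.

- A Brownian direction is a real number $a$. Its singular set is $\{a\}$, its coordinate ranges over $\mathbb R$, and its semigroup is $\nu_{a,s}$.
- A Bäcklund direction is a pair $(\lambda,\zeta)$. Its singular set is $\{\zeta,\bar\zeta\}$, its coordinate ranges over $\mathbb Z$, and its semigroup is $\nu_{\lambda,\zeta}^{*s}$.

**Proposition 5.1.** *Given finitely many directions with disjoint singular sets $K_j$, put $K=\bigcup_jK_j$. There is a $\mathcal G_K$-valued random field $E(p)$ with one coordinate $p_j$ for each direction, with $E(0)=I$, and with the following property. Along every increasing path with axis-parallel steps, the increments $E(p,q)=E(p)^{-1}E(q)$ are independent and distributed according to the corresponding semigroups. The field is unique in law.*

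*Proof.* Consider first a finite grid, that is, a product of finite sets, with least element $o$. Give the edges of one maximal increasing path independent loops with the prescribed laws.

Suppose that two consecutive edges in different directions carry $g$ and $g'$. By Proposition 4.2, almost surely $gg'=\tilde g'\tilde g$, where the singularities appear in the opposite order. Since this factorization is unique, $\tilde g'$ and $\tilde g$ are independent and have the prescribed laws. Such flips lead from our path to every other maximal path and preserve the required distribution.

We must check that the product $E(o,p)$ along a path depends only on $p$. Along one path, the coset $E(o,p)\,\mathcal G_{K\setminus K_j}$ depends only on $p_j$. A flip changes a single vertex, and each coordinate of that vertex is shared by one of its two neighbors on the path. So flips do not change these cosets. By Liouville's theorem, the cosets determine $E(o,p)$.

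This proves existence on the grid. Any field with the stated property arises from one path through the same flips, which proves uniqueness. Uniqueness implies consistency between grids, and Kolmogorov's extension theorem completes the proof. ∎

By uniqueness, $E$ has stationary increments and a conjugation-invariant law. Setting some coordinates to zero gives the field of the remaining directions. We may therefore add directions to a field whenever convenient.

**Proposition 5.2.** *Let $E$ be the field of the Brownian directions $1$ and $-1$, and put $X(t,x)=E(x-t,x+t)$. Then $h$ and $\operatorname{res}X$ have the same finite-dimensional distributions. At rational points, $\operatorname{res}X$ is a measurable function of $(X(0,x))_{x\in\mathbb Q}$.*

*Proof.* Put $u=x-t$, $v=x+t$, $U=(A-B)/2$, and $V=(A+B)/2$. Then $dh=U\,du+V\,dv$, and (1.1) becomes $\partial_vU=\partial_uV=\frac12[U,V]$. For smooth solutions, this says that

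$$dg=g\Big(\frac U{w-1}\,du+\frac V{w+1}\,dv\Big)$$

is a flat connection for every $w$.

Fix $(t,x)$ with $t>0$. For the smooth solution $(A_N,B_N)$, let $T_N$ be the transport along the initial line from $(u,u)$ to $(v,v)$. By flatness, $T_N=g_Ng_N'$. Here $g_N\in\mathcal G_{\{-1\}}$ is the transport from $(u,u)$ to $(u,v)$, and $g'_N\in\mathcal G_{\{1\}}$ is the transport from $(u,v)$ to $(v,v)$. Moreover,

$$\operatorname{res}g_N=h_N(t,x)-h_N(0,u).$$

Since $\beta=1/2$, the initial values of $U$ and $V$ are the derivatives of independent standard Brownian motions $W^\pm$. Their mollifications converge in probability to the Stratonovich rough path [FH, Chapter 10]. Hence all iterated integrals converge, with uniform factorial bounds [Ly]. It follows that $T_N\to T$ in probability in $\mathcal G_{\{\pm1\}}$, where $T$ is the transport for

$$dT=T\circ\Big(\frac{dW^+}{w-1}+\frac{dW^-}{w+1}\Big).$$

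The law of $T$ has Fourier transform $\exp((v-u)(\mathcal L_1+\mathcal L_{-1}))$. By Proposition 4.2, it is the law of $E((u,u),(v,v))$. In particular, $T=gg'$ almost surely, with $g\in\mathcal G_{\{-1\}}$ and $g'\in\mathcal G_{\{1\}}$.

Put $k_N=g^{-1}g_N$ and $l_N=g'(g_N')^{-1}$. Then $k_N-l_N=(g^{-1}T_N(g')^{-1}-I)\,l_N$. On the circle $|w+1|=1$, the function $k_N-I$ has only negative Fourier modes and $l_N-I$ has only non-negative ones. Thus

$$\|k_N-I\|_{L^2}^2+\|l_N-I\|_{L^2}^2\le o(1)\,\|l_N\|_{L^2}^2,$$

where $o(1)\to0$ in probability. This gives $k_N\to I$, and hence $\operatorname{res}g_N\to\operatorname{res}g$.

We conclude that $h(t,x)-h(0,u)=\operatorname{res}g$ and $h(0,v)-h(0,u)=\operatorname{res}T$. The same formulas express $\operatorname{res}X$ through the increments of $X(0,\cdot)$. In both cases the increments over disjoint intervals are independent and have the same laws. The case $t<0$ is symmetric. ∎

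## 6. The size of the transport matrices

For a direction $j$, let $\gamma_j(z)=\mathbb E\,\sigma(g(z))$, where $g$ is distributed according to the semigroup at time one. We write $\gamma_a$ in the Brownian case and $\gamma_{i,\zeta}$ for the direction $(\lambda_i,\zeta)$. For $z\in\mathbb H$, we also put

$$\varepsilon_a(z)=\frac y{|1+az|^2},\qquad\varepsilon_{i,\zeta}(z)=-\log|b_\zeta(w)|.$$

**Lemma 6.1.** *There is a vector $\varrho\in\mathfrak a$ for which the following hold.*

(i) *If $g$ has law $\nu_{a,s}$, then $\sigma(g(z))$ is Gaussian with mean $s\varepsilon_a^2\varrho$ and covariance $O(s\varepsilon_a^2)$.*

(ii) *The function $\gamma_{i,\zeta}$ is a real-analytic function of $\tau=b_\zeta(w)$ on $0<|\tau|<1$. With $\varepsilon=\varepsilon_{i,\zeta}$, it satisfies*

$$|\gamma_{i,\zeta}|\le C\min(\varepsilon,\varepsilon^2),\qquad\gamma_{i,\zeta}/\varepsilon\to-\lambda_i\quad\text{as }\tau\to0.$$

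*Proof.* (i) Write $1/(w-a)=c_1+ic_2$, so that $|c_2|=\varepsilon_a$. Regard $e_c$ and $ie_c$ as left-invariant vector fields on $G_{\mathbb C}$. The generator of (4.1) is $\frac12\sum_c(c_1e_c+c_2\,ie_c)^2$. Since $e_c$ commutes with $ie_c$, it acts on functions on $G_{\mathbb C}/G$ as $\frac12c_2^2\sum_c(ie_c)^2$. This is $\frac12c_2^2$ times the Laplacian of the symmetric space. On functions of $\sigma$, that Laplacian is the Euclidean Laplacian of $\mathfrak a$ plus a constant drift [He, Chapter II, §3].

(ii) Analyticity holds because $P$ ranges over a relatively compact set. Write $P(\tau)=e^Yk$ with $Y\in i\mathfrak g$ and $k\in G$. By (4.2) we have $|Y|\le C\varepsilon$, and by invariance $\mathbb EY=0$. Since $\sigma(e^Y)$ is linear in $Y$ up to an error $O(|Y|^2)$, the bound follows.

For the limit, let $\eta\in G$ be Haar distributed and independent of $P$. Then $\sigma(P)$ has the law of $\sigma(\eta P)$. Write $P=h_1\tau^{\lambda_i}h_2$, with $h_1$ and $h_2$ holomorphic near zero. Almost surely $\eta h_1(0)$ lies in the open Bruhat cell $N_-\exp(\mathfrak t_{\mathbb C})N_+$.

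Since $\lambda_i$ is antidominant, $\tau^{-\lambda_i}n\tau^{\lambda_i}$ stays bounded for bounded $n\in N_+$. Thus $\sigma(\eta P(\tau))=\lambda_i\log|\tau|+O(1)$ almost surely. By (3.1) and (4.2), dominated convergence applies. ∎

The next lemma says that the whole field lies near a single flat of $G_{\mathbb C}/G$. Fix a finite grid with least element $o$ and greatest element $o'$. For a non-singular $z\in\mathbb H$, put $\sigma_p=\sigma(E(o,p;z))$.

**Lemma 6.2.** *For all grid points $p$ and $q$,*

$$\Big\|\sigma_q-\sigma_p-\sum_j(q_j-p_j)\gamma_j(z)\Big\|_m\le C\sum_j|q_j-p_j|^{1/2}\varepsilon_j(z),\tag{6.1}$$

$$\Big\|\log\|E(p,q;z)\|-\Phi(\sigma_q-\sigma_p)\Big\|_m\le C.\tag{6.2}$$

*The constants do not depend on the grid, the points, the singular sets, or $z$.*

*Proof.* Write $E(o,p)=n_pe^{\sigma_p}k_p$. If $q$ is obtained from $p$ by an increasing axis-parallel step, then $\sigma_q-\sigma_p=\sigma(k_pE(p,q))$ by (3.1). By conjugation invariance, this has the law of $\sigma(E(p,q))$ and is independent of the earlier steps.

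In a Brownian direction, Lemma 6.1(i) now gives (6.1). In a Bäcklund direction, we obtain a sum of independent, identically distributed variables bounded by $C\varepsilon_j$, and (6.1) follows again. General points are joined by one step in each direction.

For (6.2), let $\eta\in G$ be Haar distributed and independent of $E$. Write $E(p,o')\eta=k_p'b_p$, where $k'_p\in G$ and $b_p$ lies in the Borel subgroup $B_+\supset N_+$. Then $k_p'$ is Haar distributed and independent of $k_p$. So $k_pk_p'$ is Haar distributed and almost surely equals $n_p'b_p'$, with $n'_p\in N_-$ and $b_p'\in B_+$.

The $N_-$-component of $E(o,o')\eta$ in $N_-B_+$ is then $n=n_pe^{\sigma_p}n_p'e^{-\sigma_p}$, which cannot depend on $p$. Hence $E(o,p)=n\,e^{\sigma_p}(n'_p)^{-1}k_p$, and

$$E(p,q)=k_p^{-1}n_p'\,e^{\sigma_q-\sigma_p}\,(n_q')^{-1}k_q.$$

The error in (6.2) is thus at most $\log\|n_p'\|+\log\|n_q'\|$. The entries of $n_p'$ are fixed rational functions of a Haar distributed element. The logarithm of the modulus of a non-zero real-analytic function on $G$ has moments of all orders, which completes the proof. ∎

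The functions $\gamma_{i,\zeta}$ turn out to form the Green's function of an elliptic system. For $\xi=-1/\zeta$, define a linear map $\mathsf G(z,\xi)$ of $\mathfrak a$ by $\mathsf G(z,\xi)\lambda_i=-\gamma_{i,\zeta}(z)$.

**Lemma 6.3.** *There is a linear map $\mathcal C$ of $\mathfrak a$ such that*

$$(\Delta_z-y^{-2}\mathcal C)\,\mathsf G(z,\xi)=-2\pi\delta_\xi\,\mathrm{Id}.$$

*For every $Y\in\mathfrak a$, there is a root $\alpha$ with $\alpha(Y)=\Phi(Y)$ and $\alpha(\mathcal CY)\ge0$.*

*Proof.* Let $\gamma=\sum_jc_j\gamma_j$ be a real linear combination of the $\gamma_{i,\zeta}$. We first show that $\Phi(\gamma)$ is subharmonic away from the singularities. By continuity, we may assume that the points $\zeta$ are distinct. Put $q_j=\lfloor Mc_j\rfloor$. By Lemma 6.2, the subharmonic functions $M^{-1}\mathbb E\log\|E(0,q;z)\|$ converge locally uniformly to $\Phi(\gamma)$ as $M\to\infty$.

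Fix $z_0\in\mathbb H$ and consider only those $\gamma$ that are regular at $z_0$. By Lemma 6.1(ii), their values at $z_0$ fill $\mathfrak a$. If $\gamma(z_0)\in\mathcal U_\alpha$, then $\Phi(\gamma)=\alpha(\gamma)$ near $z_0$, so $\alpha(\Delta\gamma(z_0))\ge0$.

Now suppose that $\gamma(z_0)=0$. Apply the last observation to $\gamma'+c\gamma$, where $\gamma'(z_0)\in\mathcal U_\alpha$ and $c\in\mathbb R$ is arbitrary. This gives $\alpha(\Delta\gamma(z_0))=0$ for every long root, so $\Delta\gamma(z_0)=0$. Consequently $y^2\Delta\gamma=\mathcal C(z)\gamma$ for a linear map $\mathcal C(z)$.

The maps $w\mapsto cw+a$ act transitively on $\mathbb H$, permute the functions $\gamma_{i,\zeta}$, and preserve the hyperbolic Laplacian $y^2\Delta$. Hence $\mathcal C$ is constant. We have $\alpha(\mathcal CY)\ge0$ on the closure of $\mathcal U_\alpha$, and these closures cover $\mathfrak a$.

Finally, $\mathsf G(z,\xi)=-\log|z-\xi|\,(\mathrm{Id}+o(1))$ near $\xi$. A local Newtonian potential of $y^{-2}\mathcal C\mathsf G$ is continuous. Subtracting it from $\mathsf G$ leaves a harmonic function on a punctured disc with the same logarithmic singularity. This identifies the Dirac mass. ∎

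## 7. Large-scale regularity

Choose disjoint countable dense sets $Z_1,\dots,Z_d\subset\mathbb D^+_{1/2}$. Let $\gamma^0=0,\gamma^1,\gamma^2,\dots$ enumerate the rational linear combinations of the functions $\gamma_{i,\zeta}$ with $\zeta\in Z_i$. They are smooth and bounded on $\mathbb D_1^+$ and solve $y^2\Delta\gamma=\mathcal C\gamma$ there.

For each $z_0\in\mathbb D_1^+$, the values $\gamma^k(z_0)$ are dense in $\mathfrak a$. Indeed, suppose that a linear functional annihilates $\gamma_{i,\zeta}(z_0)$ for all $\zeta\in Z_i$. By analyticity it does so for all $\zeta\neq-1/z_0$. By Lemma 6.1(ii), it then annihilates $\lambda_i$.

**Lemma 7.1 (Improved decay).** *There is a constant $C_0$ such that, for every $\theta\in(0,1/8)$, there is an integer $J$ with the following property. Let $f\colon\mathbb D_1^+\to\mathfrak a$ be measurable, and let $\psi^0,\dots,\psi^J$ be non-negative subharmonic functions on $\mathbb D_1^+$. Suppose that $\psi^0\le1$, that $\psi^0$ tends to zero on the real segment, and that*

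$$\int_{\mathbb D_1^+}\big|\psi^k-\Phi(f+\gamma^k)\big|\le\frac1J\qquad(0\le k\le J).$$

*Then $\psi^0\le C_0\theta^2$ on $\mathbb D_\theta^+$.*

*Proof.* Suppose that $f_J$ and $\psi_J^k$ are counterexamples with $J\to\infty$, where $C_0$ is chosen below. For each $k$, the sequence $\psi_J^k$ is bounded in $L^1$. Such a sequence of subharmonic functions is precompact in $L^1_{\rm loc}$ [Hö, Theorem 4.1.9]. Passing to a subsequence, we may assume that $\psi_J^k$ and $\Phi(f_J+\gamma^k)$ converge almost everywhere to a subharmonic function $\psi^k$, for every $k$.

**Step 1: The limit is continuous.** Fix $z_0$ and a long root $\alpha$. Choose $k$ so that $\gamma^k(z)+\{\Phi\le2\}\subset\mathcal U_\alpha$ for $z$ near $z_0$. Since $\psi^0\le1$, we find that $\alpha(f_J)\to\psi^k-\alpha(\gamma^k)$ almost everywhere near $z_0$. Hence $f_J$ converges almost everywhere to a function $f$.

Choose $k'$ in the same way for the root $-\alpha$. Near $z_0$, the sum $\psi^k+\psi^{k'}$ agrees almost everywhere with a smooth function. By the mean value property, it does so everywhere. Two upper semicontinuous functions with a continuous sum are continuous. Thus $f$ has a continuous version, and $\Phi(f+\gamma^k)=\psi^k$ is subharmonic for every $k$.

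**Step 2: The limit solves the equation.** Given $z_0$, a long root $\alpha$, and $\delta>0$, choose $k$ so that $(f+\gamma^k)(z_0)$ lies in $\mathcal U_\alpha$ and has norm less than $\delta$. Then $\alpha(f+\gamma^k)$ is subharmonic near $z_0$. There we have, in the sense of distributions,

$$\Delta\alpha(f)\ge-y^{-2}\alpha(\mathcal C\gamma^k)\ge y^{-2}\big(\alpha(\mathcal Cf)-C\delta\big).$$

Since $z_0$, $\delta$, and the sign of $\alpha$ are arbitrary, $y^2\Delta f=\mathcal Cf$ on $\mathbb D_1^+$.

**Step 3: Quadratic decay.** By (3.2), $|f|\le Cy$ on $\mathbb D^+_{3/4}$. Interior estimates on discs of radius $y/10$ give $|\nabla f|\le C$ on $\mathbb D^+_{2/3}$. Let $\chi$ be a cutoff supported in $|z|<2/3$ and equal to one on $|z|\le1/2$. Then

$$(\Delta-y^{-2}\mathcal C)(\chi f)=R:=2\nabla\chi\cdot\nabla f+f\Delta\chi.$$

The function $R$ is bounded and supported in $1/2\le|z|\le2/3$. By Lemma 6.3, the function

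$$F(z)=\chi f(z)+\frac1{2\pi}\int\mathsf G(z,\xi)R(\xi)\,d^2\xi$$

solves $y^2\Delta F=\mathcal CF$ on $\mathbb H$. Lemma 6.1(ii) gives $|\mathsf G|\le C\min(\varepsilon,\varepsilon^2)$, where $\varepsilon=\log|(z-\bar\xi)/(z-\xi)|$ is the Green's function of $\mathbb H$. Hence $F$ tends to zero on $\mathbb R\cup\{\infty\}$.

By the last statement of Lemma 6.3, $\Phi(F)$ is touched from below at every point by a function $\alpha(F)$ whose Laplacian at that point is non-negative. So $\Phi(F)+\delta|z|^2$ has no local maximum for any $\delta>0$, and therefore $F=0$.

For $|z|\le1/4$ and $\xi$ in the support of $R$, we have $\varepsilon\le Cy$. Thus $|f|\le Cy^2$ on $\mathbb D^+_{1/4}$, with $C$ depending only on $\mathfrak g$.

**Step 4: Conclusion.** Extend $\psi_J^0$ by zero to the disc. The mean value inequality and bounded convergence give

$$\sup_{\mathbb D^+_\theta}\psi_J^0\le\frac1{\pi\theta^2}\int_{\mathbb D^+_{2\theta}}\psi_J^0\le C\theta^2+o(1).$$

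This is a contradiction if $C_0>C$. ∎

**Proposition 7.2 (Comparison of flows).** *Let $E$ be the field of four Brownian directions $a_j\in[-2,2]$, and let $L\ge L_0:=2^8$. Suppose that $|q-p|\le R_0L^3$ and*

$$\Big|\sum_j(q_j-p_j)\gamma_{a_j}(z)\Big|\le R_0\big(L^2|z|^4+L^3|z|^5\big)\qquad\text{on }\mathbb D^+_{1/4}.$$

*Then, for all $m\ge1$ and $\epsilon>0$,*

$$\|D_{1/L}(E(p,q))\|_m\le C_{R_0,m,\epsilon}\,L^{-1/16+\epsilon}.$$

*Proof.* We write $D_r=D_r(E(p,q))$.

**Step 1: One scale.** Fix $\theta\in(0,1/8)$. We claim that, for all $r\le1/8$, $M\ge1$, and $m\ge1$,

$$\mathbb P\big(D_r\le M,\ D_{\theta r}>C_0\theta^2M\big)\le C_{\theta,m}M^{-m}.\tag{7.1}$$

Let $J$ be as in Lemma 7.1. For each of the finitely many $\gamma_{i,\zeta}$ that occur in $\gamma^1,\dots,\gamma^J$, add the direction $(\lambda_i,\zeta/r)$ to the field. Note that $\gamma_{i,\zeta/r}(rz)=\gamma_{i,\zeta}(z)$, and that $\varepsilon_{i,\zeta/r}(rz)\le\log3$ for $z\in\mathbb D_1^+$.

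Let $q^k$ be obtained from $q$ by moving in the new directions by the integer parts of $M$ times the coefficients of $\gamma^k$. On a grid containing all of these points, set

$$\psi^k(z)=M^{-1}\log\|E(p,q^k;rz)\|,\qquad f(z)=M^{-1}(\sigma_q-\sigma_p)(rz).$$

We apply (6.2) to the pair $(p,q^k)$ and (6.1) to the pair $(q,q^k)$. This gives

$$\|\psi^k(z)-\Phi(f(z)+\gamma^k(z))\|_{2m}\le C_{\theta,m}M^{-1/2},$$

uniformly in $z\in\mathbb D^+_1$. By the inequalities of Minkowski and Markov, the integral condition in Lemma 7.1 fails with probability at most $C_{\theta,m}M^{-m}$. This proves (7.1).

**Step 2: Iteration.** Lemma 6.2 and the mean value inequality show that, for $r\le1/8$,

$$\|D_r\|_m\le C\big(1+L^{3/2}r+L^2r^4+L^3r^5\big).\tag{7.2}$$

At $r_0=L^{-3/8}$, the right-hand side is $O(L^{9/8})$. Choose $\theta$ so that $C_0\theta^2\le\theta^{2-\epsilon}$, and put

$$r_k=\theta^kr_0,\qquad M_k=\theta^{(2-\epsilon)k}L^{9/8+\epsilon}.$$

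Let $k_*$ be the last index with $r_{k_*}\ge L^{-15/16}$. Then $\theta^{k_*}$ is comparable to $L^{-9/16}$, so $L^\epsilon\le M_{k_*}\le CL^{2\epsilon}$.

By (7.1) and (7.2), we have $D_{r_k}\le M_k$ for all $k\le k_*$, except on an event whose probability decays faster than any power of $L$. On that event we use $D_{r_{k_*}}\le D_{r_0}$ and the Cauchy–Schwarz inequality. It follows that $\|D_{r_{k_*}}\|_m\le CL^{2\epsilon}$. Finally, (3.3) gives $D_{1/L}\le CL^{-1/16}D_{r_{k_*}}$. ∎

## 8. Scaling limit and mixing

### 8.1. Convergence

Let $X$ be as in Proposition 5.2, and define

$$X_L(t,x;z)=X(L^3t,L^2x;z/L).$$

Then $\operatorname{res}X_L$ has the finite-dimensional distributions of $h_L$.

Let $1<\varkappa\le2$, and let $E$ be the field of the directions $(1,-1,\varkappa,-\varkappa)$. Given $(t,x)$, put

$$p=(L^2x-L^3t,\ L^2x+L^3t,\ 0,\ 0),$$

$$q=(0,\ 0,\ L^2x-L^3t/\varkappa,\ L^2x+L^3t/\varkappa).$$

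As a field in $(t,x)$, the loop $E(p;z/L)$ has the law of $X_L$. By Brownian scaling in (4.1), $E(0,0,\varkappa^2u,\varkappa^2v;z/\varkappa)$ is the field of the directions $\pm1$. Hence $E(q;z/L)$ has the law of $X_{L/\varkappa}$.

The two points satisfy

$$\sum_j(q_j-p_j)=\sum_j(q_j-p_j)a_j=0,\qquad\sum_j(q_j-p_j)a_j^2=2(\varkappa^2-1)L^2x.$$

By Lemma 6.1(i), there is a real quadratic form $Q$ such that

$$\gamma_a(z)=y^2\big(1-4a\operatorname{Re}z+a^2Q(z)+O(|z|^3)\big)\varrho.$$

Thus Proposition 7.2 applies, uniformly in $\varkappa$ and for $(t,x)$ in compact sets. Together with (3.3), it shows that the two fields are coupled so that

$$\big\|D_1\big(X_L(t,x)^{-1}X_{L/\varkappa}(t,x)\big)\big\|_m+\|h_L(t,x)-h_{L/\varkappa}(t,x)\|_m\le CL^{-1/16+\epsilon}.\tag{8.1}$$

We sum (8.1) over dyadic scales. This shows that the finite-dimensional distributions of $h_L$ are Cauchy in the $m$-th Wasserstein distance, and that they converge at the rate $L^{-1/16+\epsilon}$.

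The quantity $D_1$ is subadditive under multiplication, and Lemma 6.2 controls it for $L_0/2\le L\le L_0$. The same summation therefore gives

$$\sup_{L\ge L_0}\ \sup_{|t|,|x|\le1}\|D_1(X_L(t,x))\|_m<\infty.\tag{8.2}$$

By (3.3), this implies $\|h(t,0)\|_m\le C|t|^{1/3}$ for $|t|\ge L_0^3$. For smaller $t$ the same bound holds, because $h(t,0)$ is a difference of two centered Gaussians of variance $O(|t|)$. By stationarity,

$$\|h_L(t,x)-h_L(t',x')\|_m\le C\big(|t-t'|^{1/3}+|x-x'|^{1/2}\big).$$

Kolmogorov's criterion gives tightness, so $h_L$ converges in law to a continuous field $\mathfrak h$. The properties in Theorem 1.3(i) follow from the corresponding properties of $h$ and from the convergence. The expansion in (iii) holds with $\kappa_m=\|\mathfrak h(1,0)\|_m$. It remains to prove (ii) and the positivity of $\kappa_m$.

### 8.2. The hidden Lorentz symmetry

For $|\theta|<1$, put

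$$\varphi_\theta(z)=\frac{z+\theta}{1+\theta z},\qquad e^{\chi}=\Big(\frac{1+\theta}{1-\theta}\Big)^2.$$

Let $\mathsf L_\theta$ be the boost $(u,v)\mapsto(e^\chi u,e^{-\chi}v)$. In Cartesian coordinates,

$$\mathsf L_\theta(t,x)=(t\cosh\chi-x\sinh\chi,\ x\cosh\chi-t\sinh\chi).$$

For a loop $g$ and a field $X$, define

$$\Theta_\theta g(z)=g(\varphi_\theta(z))\,g(\varphi_\theta(0))^{-1},\qquad X^\theta(p)=\Theta_\theta X(\mathsf L_\theta p).\tag{8.3}$$

**Lemma 8.1.** *The laws of $X^\theta$ and $X$ agree on all events that are invariant under simultaneous conjugation by $G$.*

*Proof.* Let $a=\pm1$, and write $c(z)=1/(w-a)=-z/(1+az)$. A computation gives

$$c(\varphi_\theta(z))-c(\theta)=c_a\,c(z),\qquad c_a=\frac{1-a\theta}{1+a\theta}.$$

If $g_s$ solves (4.1), then $\Theta_\theta g_s$ solves the same equation driven by $c_a\int\operatorname{Ad}(g_s(\theta))\circ dW_s$, where $g_s(\theta)\in G$ is the value at $z=\theta$. The Itô correction of this integral is proportional to $\sum_c[e_c,e_c]=0$. By Lévy's characterization, the integral is a standard Brownian motion. Thus $\Theta_\theta$ maps $\nu_{a,s}$ to $\nu_{a,c_a^2s}$, and the boost exactly compensates for this change of time.

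Now fix a finite grid in null coordinates with least element $o$. Consider the field $p\mapsto\Theta_\theta E(\mathsf L_\theta o,\mathsf L_\theta p)$. Along an increasing path, its increments are the images under $\Theta_\theta$ of the original increments, conjugated by elements of $G$ that depend only on earlier steps. They are therefore independent and have the laws required in Proposition 5.1. The increments of $X^\theta$ on the grid differ from these by a single conjugation.

This proves the claim for invariant cylinder functions. By averaging over $G$, these are dense among the invariant functions. ∎

### 8.3. A criterion for mixing

For a loop-valued field $X$ on $\mathbb R^2$, define the shifts and the time slices by

$$S_pX=X(p)^{-1}X(p+\cdot),\qquad\Sigma_t=\big((S_{(t,0)}X)(0,x)\big)_{x\in\mathbb Q}.$$

We also use (8.3) in a Galilean form, for loops that are entire in $z$. In that form $\varphi_\theta(z)=z+\theta$ and $\mathsf L_\theta(t,x)=(t,x-4\theta t)$.

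**Lemma 8.2.** *Let $X$ be stochastically continuous with $X(0)=I$, and let its law be invariant under shifts and conjugation. Suppose that $X(0,\cdot)$ has independent increments. Suppose also that the conclusion of Lemma 8.1 holds for all $|\theta|<1$, in the Lorentzian or the Galilean form. Then, for all square-integrable functions $F$ and $F'$ of a slice,*

$$\mathbb E[F(\Sigma_t)F'(\Sigma_0)]\to\mathbb EF(\Sigma_0)\,\mathbb EF'(\Sigma_0)\qquad\text{as }t\to\infty.$$

*Proof.* **Step 1: Invariant observables.** The shifts act as a strongly continuous unitary group on the separable Hilbert space of conjugation-invariant $L^2$-functionals of $X$. Let $\mathfrak m_F$ be the spectral measure of $F$, in the variables $\xi=(\omega,k)$ dual to $(t,x)$. Let $\mathfrak m$ be a finite measure with $\mathfrak m_F\ll\mathfrak m$ for all $F$.

By assumption, $F\mapsto F^\theta$, where $F^\theta(X)=F(X^\theta)$, is an isometry. The fields $S_p(X^\theta)$ and $(S_{\mathsf L_\theta p}X)^\theta$ differ by a conjugation. Hence

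$$\mathfrak m_F(\mathcal Y)=\mathfrak m_{F^\theta}\{\xi:\mathsf L_\theta^T\xi\in\mathcal Y\}$$

for every Borel set $\mathcal Y$.

Let $\mathcal Z\subset\mathbb R$ be a Borel set of Lebesgue measure zero, and put $\mathcal Y=\{\omega\in\mathcal Z,\ k\ne0\}$. Fix $\xi$. Either $\mathsf L_\theta^T\xi$ stays in $\{k=0\}$, or its first component is a non-constant analytic function of $\theta$. In both cases $\mathsf L_\theta^T\xi\notin\mathcal Y$ for almost every $\theta$. By Fubini's theorem, there is a $\theta$ with $\mathfrak m\{\mathsf L_\theta^T\xi\in\mathcal Y\}=0$. Thus $\mathfrak m_F(\mathcal Y)=0$.

Let $F$ be a centered invariant function of $\Sigma_0$. The spatial shift is ergodic on slices, so $\mathfrak m_F\{k=0\}=0$. The $\omega$-marginal of $\mathfrak m_F$ is therefore absolutely continuous. The Riemann–Lebesgue lemma now proves the claim for invariant $F$ and $F'$.

**Step 2: General observables.** Let $\Pi$ be a weak limit point of the laws of $(\Sigma_t,\Sigma_0)$. It is invariant under the simultaneous unit shift in space. So are its images $\Pi_{g,g'}$ under conjugation of the two slices by $g$ and $g'$.

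By Step 1, the average of $\Pi_{g,g'}$ over $G\times G$ is the product measure. The product measure is ergodic for the unit shift, since it is generated by independent, identically distributed blocks. An ergodic measure is extremal, so $\Pi_{g,g'}$ equals the product measure for almost every $(g,g')$. Hence $\Pi$ is the product measure.

Since the marginals do not depend on $t$, the convergence extends from bounded continuous functions to $L^2$. ∎

### 8.4. Proofs of the main theorems

*Proof of Theorem 1.2.* By Proposition 5.2, we may realize $h$ as the continuous modification of $\operatorname{res}X$. It is then a measurable function of $\Sigma_0$, and so is $(A(0),B(0))$. By stationarity, $(A(t),B(t))$ is the same function of $\Sigma_t$. The theorem follows from Lemmas 8.1 and 8.2. ∎

*Proof of Theorem 1.3.* After Section 8.1, only (ii) and the positivity of $\kappa_m$ remain.

Let $0<\delta\le1$, $|t|\le\delta^3$, $|x|\le\delta^2$, and $L\ge L_0/\delta$. Applying (8.2) at the scale $\delta L$, we see that $D_{1/\delta}(X_L(t,x))$ has uniformly bounded moments. By Cauchy's estimates, $X_L(t,x)$ is then close to $I$ in probability on any fixed disc, provided that $\delta$ is small.

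Since the increments are stationary, $X_L(p)$ is tight on every disc and asymptotically equicontinuous in probability in $p$. Along a subsequence, the finite-dimensional distributions of $X_L$ thus converge to those of a stochastically continuous field $\mathfrak X$ of entire loops. The convergence persists when the points $p$ are replaced by convergent sequences.

The law of $\mathfrak X$ is invariant under shifts and conjugation, and $\mathfrak X(0,\cdot)$ has independent increments. Moreover, $\operatorname{res}\mathfrak X$ has the finite-dimensional distributions of $\mathfrak h$.

We now apply Lemma 8.1 with the parameter $\theta/L$. In the rescaled variables, the Möbius map becomes

$$z\mapsto\frac{z+\theta}{1+\theta z/L^2},$$

which converges to $z+\theta$. Since $\chi=4\theta/L+O(L^{-3})$, the boost becomes

$$(t,x)\mapsto\big(t\cosh\chi-L^{-1}x\sinh\chi,\ x\cosh\chi-Lt\sinh\chi\big),$$

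which converges to $(t,x-4\theta t)$. Hence $\mathfrak X$ satisfies the Galilean form of Lemma 8.1, and Lemma 8.2 gives (ii).

Finally, suppose that $\kappa_m=0$. By scaling and stationarity, we would have $\mathfrak h(t,x)=\mathfrak h(0,x)$ almost surely for all $t>0$ and all $x$. This contradicts (ii). ∎
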